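\documentclass{article}

\begin{document}

\newtheorem{thm}{Theorem}
\newtheorem{obs}{Observation}
\newcommand{\bR}{{\bf R}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\oOm}{\overline{\Omega}}
\newcommand{\tOm}{\tilde{\Omega}}
\newcommand{\oom}{\overline{\omega}}

\title{The affine Plateau problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The Plateau problem of Chern and Calabi \cite{kn:Ch}, \cite{kn:Ca} asks for an affine maximal hypersurface with a given boundary and given tangent planes along that boundary. Trudinger and Wang \cite{kn:TW2} found weak solutions by maximising the affine area, and proved their interior regularity for graphs in dimension two. We show here that, for smooth and uniformly convex data, the maximisers are classical solutions in {\it every} dimension: they are smooth in the interior and they have the prescribed tangent planes. The argument also solves the corresponding boundary value problem for a large part of the family of fourth order equations studied by Donaldson in \cite{kn:D}.

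\section{The main results}

Let $n\geq 2$. The affine area of a convex body in $\bR^{n+1}$ is the integral over its boundary of the Gauss curvature (which exists almost everywhere) raised to the power $1/(n+2)$. A smooth hypersurface with definite second fundamental form is {\it affine maximal} if it is stationary for this integral. Fix a convex body $K_{0}$ whose boundary is smooth, with positive Gauss curvature, and a domain $M_{0}\subset\partial K_{0}$ with smooth boundary $\Gamma$. Put $\Sigma=\partial K_{0}\setminus M_{0}$.

\begin{thm}
Suppose that the Gauss image of $M_{0}$ contains no open hemisphere. Then the affine area attains its maximum among the convex bodies whose boundary contains $\Sigma$. Every maximiser $K$ is strictly convex with $C^{1}$ boundary, and $M=\partial K\setminus\Sigma$ is a smooth affine maximal hypersurface of positive Gauss curvature. In particular $M$ has boundary $\Gamma$, and the same tangent planes as $M_{0}$ at all points of $\Gamma$.
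\end{thm}

For graphs we can say more. If $u$ is a convex function on a domain in $\bR^{n}$, let $(u^{ij})$ be the inverse of its Hessian, $J=\det(u_{ij})$ and $U^{ij}=Ju^{ij}$. Repeated indices are summed. The equations of \cite{kn:D} are the Euler-Lagrange equations of the functionals $\int\psi(J)$, where $\psi$ is smooth on $(0,\infty)$ and $\psi''>0$. We set $\theta(t)=2+t\psi'''(t)/\psi''(t)$ and assume that
\begin{equation} \theta_{0}\leq\theta(t)\leq 1-\theta_{0} \label{theta}\end{equation}
for some $\theta_{0}>0$. If $\psi(t)=-t^{\alpha}$ with $0<\alpha<1$ then $\theta=\alpha$, and the affine area is the case $\alpha=1/(n+2)$. By (\ref{theta}) the function $w(J)=\int_{J}^{\infty}\psi''$ is a decreasing diffeomorphism of $(0,\infty)$. Allowing a right hand side, the boundary value problem is
\begin{equation} U^{ij}w_{ij}=f \ \ \ {\rm in}\ \Omega, \label{eqn}\end{equation}
\begin{equation} u=\varphi,\ \ \ Du=D\varphi \ \ \ {\rm on}\ \partial\Omega. \label{bc}\end{equation}
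Here $\Omega$ is a bounded domain with smooth boundary, not necessarily convex, $f\in C^{\infty}(\oOm)$, and $\varphi$ is smooth with positive definite Hessian on an open neighbourhood $\Omega'$ of $\oOm$. A {\it classical solution} is a function in $C^{\infty}(\Omega)\cap C^{1}(\oOm)$, with positive definite Hessian in $\Omega$, which satisfies (\ref{eqn}) and (\ref{bc}).

\begin{thm}
(a) Let $\psi(t)=-t^{\alpha}$ with $0<\alpha<1/n$. Among the locally convex functions $v$ on $\Omega'$ which equal $\varphi$ outside $\Omega$, there is exactly one which maximises
$$ \int_{\Omega}\left((\det D^{2}v)^{\alpha}-fv\right), $$
and it is a classical solution.

(b) Let $\psi$ satisfy (\ref{theta}), let $\Omega'$ be convex, and suppose that either $f=0$ or $\sup\theta<1/n$. Then there is a classical solution.
\end{thm}

For the affine area, the existence of maximisers and their uniqueness in the graph case are due to Trudinger and Wang \cite{kn:TW2}. Their solutions satisfy the second condition in (\ref{bc}) in the relaxed form $Du(\Omega)\subset D\varphi(\oOm)$, and when $n\geq3$ their interior estimates apply only if the maximiser is known to be strictly convex. As far as we know, neither strict convexity nor (\ref{bc}) had been established in any dimension $n\geq 3$. (The problem in which $w$ is prescribed on the boundary, in place of $Du$, is well understood in all dimensions \cite{kn:TW3}, \cite{kn:Le}. There the boundary values of the determinant are part of the data.) We will see that the two missing statements are exchanged by the Legendre transform, and that both follow from a single estimate.

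\section{The proof}

We write $u^{*}(\xi)=\sup_{x}(x\cdot\xi-u(x))$ for the Legendre transform and $\partial u$ for the subdifferential. A {\it face} of $u$ is the set on which it agrees with a supporting affine function, so the sets $\partial u(x)$ are the faces of $u^{*}$. We write $x=(x',x_{n})$, $\xi=(\xi',\xi_{n})$ and $e_{n}=(0,1)$. We use three standard facts.

\begin{itemize}
\item[(A)] Suppose that $\det D^{2}u$ lies between two positive constants on an open set, in the sense of Alexandrov. Then a face of $u$ with an extreme point in this set is a single point \cite{kn:C1}. If $u$ is strictly convex on the set then it is $C^{1}$ there \cite{kn:C3}.

\item[(B)] Suppose that a sequence of convex $C^{4}$ functions converges locally uniformly to a strictly convex function, that their determinants lie between two positive constants, and that the quantities $U^{ij}w_{ij}$ are uniformly bounded. Then the functions $w$ are locally bounded in some $C^{\gamma}$ (\cite{kn:CG}, and \cite{kn:TW4} for the inhomogeneous equation). So the sequence is locally bounded in $C^{2,\gamma}$ \cite{kn:C2}, and linear theory bounds $w$ locally in $W^{2,p}$ for all $p<\infty$.

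\item[(C)] The affine area, and the integral $\int(\det D^{2}v)^{\alpha}$ for $0<\alpha<1$, are upper semicontinuous under uniform convergence \cite{kn:Lu}, \cite{kn:TW1}, \cite{kn:TW2}. We have $\int(\det D^{2}v)^{\alpha}dx=\int(\det D^{2}v^{*})^{1-\alpha}d\xi$ over corresponding sets. Likewise the affine area of any convex body is the integral over the unit sphere of the product of the principal radii, to the power $(n+1)/(n+2)$ \cite{kn:H}.
\end{itemize}

Let $v$ be a $C^{4}$ function with positive definite Hessian, $J=\det D^{2}v$ and $F=\log J$. Put $\Delta g=v^{ij}g_{ij}$ and $\langle\nabla g,\nabla h\rangle=v^{ij}g_{i}h_{j}$. We will work with the inequality
\begin{equation} \Delta F\geq\theta_{0}|\nabla F|^{2}-C_{0}(J^{-1}+J^{\kappa}), \label{S}\end{equation}
where $0\leq\kappa<1/n$. Say that a convex function is {\it admissible} on an open set if it is a locally uniform limit there of functions $v_{m}$ which satisfy (\ref{S}) with fixed constants. This property is unaffected by affine changes of the variable $x$ and by the addition of affine functions.

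If $\beta$ is a function of $\xi=Dv$, and $\beta^{i},\beta^{ij}$ are its derivatives with respect to $\xi$, the chain rule and the identity $F_{k}=v^{ij}v_{ijk}$ give
\begin{equation} \Delta\beta=v_{ij}\beta^{ij}+\langle\nabla F,\nabla\beta\rangle,\ \ \ \ |\nabla\beta|^{2}=v_{ij}\beta^{i}\beta^{j},\ \ \ \ \langle\nabla g,\nabla\beta\rangle=g_{i}\beta^{i}. \label{chain}\end{equation}

From now on $\psi$ satisfies (\ref{theta}), and either $f=0$ and $\kappa=0$, or $f$ is bounded and $\kappa=\sup\theta<1/n$.

\begin{obs}
Suppose that $v$ satisfies $Jv^{ij}w_{ij}=f+P-P^{*}J$, where $P,P^{*}\geq0$. Then $v$ satisfies (\ref{S}) where $P\leq C$, and $v^{*}$ satisfies (\ref{S}) where $P^{*}\leq C$, with $C_{0}$ depending only on $C,\psi,f$.
\end{obs}

Indeed, the equation can be written as
\begin{equation} \Delta F-(1-\theta(J))|\nabla F|^{2}=-\frac{f+P-P^{*}J}{J^{2}\psi''(J)}. \label{Feq}\end{equation}
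The logarithmic derivative of $t^{2}\psi''(t)$ is $\theta(t)/t$, so the denominator is at least $c\min(1,J^{\sup\theta})$. This gives the first assertion. For $v^{*}$ the determinant is $J^{-1}$ and its logarithm is $F^{*}=-F$. By (\ref{chain}),
$$ v_{ij}(F^{*})^{ij}=-\Delta F+|\nabla F|^{2}=\theta(J)|\nabla F^{*}|^{2}+\frac{f+P-P^{*}J}{J^{2}\psi''(J)}, $$
and the last term is at least $-C_{0}(J+J^{-\kappa})$ where $P^{*}\leq C$.

\

The second part of the next statement is the estimate on which everything rests. The essential point is that the constant does not depend on any positive lower bound for $\beta$.

\begin{obs}
Let $v$ satisfy (\ref{S}) on the closure of a bounded convex domain $\omega$, and let $\ell$ be an affine function such that $\eta=\ell-v$ is negative on $\partial\omega$. Put $N=\max(n,1/\theta_{0})$. Then the following hold on $\{\eta>0\}$.

(i) $\eta^{N}J\leq C$.

(ii) If $x_{n}\geq1/2$ on $\omega$, and if
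$$ \beta=x\cdot\xi-v-c|\xi'|^{2}+\epsilon\ \ \ \ \ \ (\xi=Dv) $$
is positive on $\oom$, where $c>0$ and $0\leq\epsilon\leq1$, then $\eta^{N}J\leq C\beta$.

Here $C$ depends only on $n,c$, the constants in (\ref{S}) and bounds for $|x|$, $|v|$, $|Dv|$, $|\ell|$, $|D\ell|$ on $\omega$.
\end{obs}

To treat the two parts together we take $\beta=1+\sup|Dv|^{2}-|\xi|^{2}$ in case (i). In case (ii) we have $\beta=v^{*}(\xi)-c|\xi'|^{2}+\epsilon$. So in both cases $\beta$ and the $\beta^{i}$ are bounded. Consider a point of $\{\eta>0\}$ at which $\eta^{N}J/\beta$ is largest. We may suppose that $J\geq\beta$ there. Put $a=\nabla\log\eta$ and $b=\nabla\log\beta$, so that $\nabla F=b-Na$ at this point. Using $\Delta\eta=-n$, (\ref{chain}) and (\ref{S}), we get
\begin{eqnarray*}
0&\geq&\Delta F-\frac{Nn}{\eta}-N|a|^{2}-\frac{v_{ij}\beta^{ij}}{\beta}-\langle\nabla F,b\rangle+|b|^{2}\\
&\geq&\theta_{0}|b|^{2}+(\theta_{0}N^{2}-N)|a|^{2}+(1-2\theta_{0})N\langle a,b\rangle\\
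&&\ \ -\frac{Nn}{\eta}-\frac{v_{ij}\beta^{ij}}{\beta}-C_{0}(J^{-1}+J^{\kappa}).
\end{eqnarray*}
The coefficient of $|a|^{2}$ is non-negative. The cross term involves no second derivatives of $v$, since $\langle a,b\rangle=\eta_{i}\beta^{i}/(\eta\beta)$, and so it is at most $C/(\eta\beta)$ in absolute value. Multiplying by $\beta$, we find
\begin{equation} \theta_{0}\frac{v_{ij}\beta^{i}\beta^{j}}{\beta}-v_{ij}\beta^{ij}\leq CA,\ \ \ \ \ \ A=\eta^{-1}+J^{\kappa}. \label{key}\end{equation}

In case (i) we have $-v_{ij}\beta^{ij}=2\sum_{i}v_{ii}$, so $J\leq CA^{n}$. Since $n\kappa<1$ this implies $J\leq C\eta^{-n}$, as required.

In case (ii) we have $-v_{ij}\beta^{ij}=2c\sum_{i<n}v_{ii}-n$, and $(\beta^{i})$ is the vector $e=x-2c(\xi',0)$. So (\ref{key}) gives $v_{ii}\leq CA$ for each $i<n$, and $v_{ee}\leq C\beta A$. The basis $e_{1},\dots,e_{n-1},e$ has determinant $x_{n}$, and Hadamard's inequality yields
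$$ x_{n}^{2}J\leq v_{ee}\prod_{i<n}v_{ii}\leq C\beta A^{n}. $$
As before this implies $J\leq C\eta^{-n}$. Hence $A\leq C\eta^{-1}$, and so $J\leq C\beta\eta^{-n}$.

\

Part (i) has the following consequence.
\begin{itemize}
\item[(D)] Let $u=\lim v_{m}$ be admissible on an open set $O$. Suppose that $x_{0}\in O$ lies in a compact face contained in $O$, or that $x_{0}$ is an extreme point of a face. Then the determinants of the $v_{m}$ are uniformly bounded near $x_{0}$. So $\det D^{2}u\leq C$ there, in the sense of Alexandrov.
\end{itemize}
We need $\omega$, with closure in $O$, and $\ell$ such that $\ell<u$ on $\partial\omega$ and $\ell(x_{0})>u(x_{0})$. In the first case take a small convex neighbourhood of the face, and add a small constant to the supporting function. In the second case take a small ball about $x_{0}$. The point $(x_{0},u(x_{0}))$ is an extreme point of the epigraph, so it lies strictly below the convex hull of the graph over $\partial\omega$.

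We also note that an upper bound for $\det D^{2}u^{*}$ near the set $\partial u(x_{0})$ gives a positive lower bound for $\det D^{2}u$ near $x_{0}$, because $E\subset\partial u^{*}(\partial u(E))$ for any set $E$.

\

Part (ii) shows that a segment in the graph cannot come to an end if the function is quadratic, in a two-sided sense, in the transverse directions.

\begin{obs}
Let $u$ be admissible near $e_{n}$, with $u(e_{n})=0$. Suppose that there is $c>0$ such that
\begin{equation} u(x)\geq c|x'|^{2},\ \ \ \ \ \ x\cdot\xi-u(x)\geq c|\xi'|^{2} \label{quad}\end{equation}
for all $x$ near $e_{n}$ and $\xi\in\partial u(x)$. Then $u(te_{n})=0$ for some $t>1$.
\end{obs}

Suppose not, so that $u$ is positive off the half-line $\{te_{n}:t\leq1\}$. Let $\omega$ be a ball of small radius $2r$ about $e_{n}$. On the compact set $\partial\omega\cap\{x_{n}\geq1-3r/2\}$ we have $u>0$. So a small positive multiple $\ell$ of $x_{n}-1+r$ satisfies $\ell<u$ on $\partial\omega$, and $\ell(e_{n})>u(e_{n})$.

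Let $v_{m}$ be the approximating sequence. Every limit of points $(x,Dv_{m}(x))$, with $x\in\oom$, belongs to the graph of $\partial u$. By the second inequality in (\ref{quad}), the hypothesis of Observation 2(ii) therefore holds for $v_{m}$ with some $\epsilon_{m}\rightarrow0$. Since $u\geq0$, we obtain a smaller ball $\omega'$ about $e_{n}$ on which
\begin{equation} \det D^{2}v_{m}\leq C\,x\cdot Dv_{m}+o(1) \label{small}\end{equation}
as $m\rightarrow\infty$.

Now choose a small $\delta>0$, then a much smaller $\tau>0$, and consider the set of slopes
$$ Q=\{\xi:\ |\xi'|\leq\sqrt{\delta\tau},\ \ \tau\leq\xi_{n}\leq2\tau\}. $$
The constants below do not depend on $\delta$ or $\tau$. If $\xi\in Q$ and $x$ minimises $u(x)-\xi\cdot x$ on $\oom$, comparison with the point $e_{n}$ gives
$$ c|x'|^{2}\leq u(x)\leq\xi'\cdot x'+\xi_{n}(x_{n}-1). $$
The function $u$ has a positive lower bound on $\oom\cap\{x_{n}\geq1+\delta\}$, so $x_{n}<1+\delta$ once $\tau$ is small. The same inequality then gives $|x'|\leq C\sqrt{\delta\tau}$, and after that $1-x_{n}\leq C\delta$. Thus all these minimum points lie in an open cylinder $Z\subset\omega'$ of radius $C\sqrt{\delta\tau}$ and height $C\delta$. The same is true for $v_{m}$ when $m$ is large, so $Q\subset Dv_{m}(Z)$. At points of $Z$ which map into $Q$, the right hand side of (\ref{small}) is at most $C\tau$ for large $m$. Hence $|Q|\leq C\tau|Z|$, that is,
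$$ (\delta\tau)^{(n-1)/2}\,\tau\leq C\tau\,(\delta\tau)^{(n-1)/2}\,\delta. $$
This is false when $\delta$ is small.

\

The boundary data of the Plateau problem supply exactly the two inequalities (\ref{quad}). The first comes from the tangent planes and the second from the boundary itself.

\begin{obs}
Let $K\subset\bR^{n+1}$ be a closed convex set with non-empty interior. Suppose that $\partial K$ contains a smooth hypersurface with boundary $S$, whose second fundamental form is definite up to $\partial S$. Let $y\in\partial S$, and let $p\neq y$ be an extreme point of $K\cap T_{y}S$. Then there are no affine co-ordinates in which $K$ is, near $p$, the epigraph of an admissible function.
\end{obs}

Suppose that there are such co-ordinates $(x,x_{n+1})$, and let $u$ be the function. The tangent planes of $S$ support $K$. In particular $T_{y}S$ supports $K$ at $p$, so it is not vertical. By changes which preserve admissibility we can arrange that $y=0$, that $T_{y}S=\{x_{n+1}=0\}$, that $T_{y}\partial S=\{x_{n}=x_{n+1}=0\}$, and that near $y$ the hypersurface $S$ lies in the graph of a function $|x|^{2}/2+O(|x|^{3})$. Then the points of $\partial S$ near $y$ have the form $(z,0,0)+O(|z|^{2})$, with $z\in\bR^{n-1}$. The tangent plane of $S$ at such a point is the graph of an affine function $z\cdot x'+O(|z|^{2})(1+|x|)$.

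The set $K$ lies above these planes. Taking $z$ to be a small multiple of $x'$, we get $x_{n+1}\geq c|x'|^{2}$ on any bounded part of $K$. So $p$ is on the $x_{n}$-axis, and after multiplying $x_{n}$ by a constant we have $p=(e_{n},0)$. Next let $x$ be near $e_{n}$ and $\xi\in\partial u(x)$. The corresponding supporting plane lies below $\partial S$, and $\xi$ is bounded, so
$$ x\cdot\xi-u(x)\geq\xi'\cdot z-C|z|^{2} $$
for all small $z$. Taking $z$ to be a small multiple of $\xi'$ completes the proof of (\ref{quad}). By Observation 3 the segment from $y$ to $p$ continues beyond $p$ in $K\cap T_{y}S$, which is a contradiction.

\

It remains to produce admissible functions. This is simplest on a torus. Fix $L>0$ and let ${\cal P}$ be the set of convex functions $v$ on $\bR^{n}$ such that $v-|x|^{2}/2$ is periodic under $L\bZ^{n}$. This set is preserved by the Legendre transform, and the periodic parts of its members are uniformly Lipschitz. A convex function given near a compact convex set agrees, on a smaller neighbourhood, with a member of ${\cal P}$ for some large $L$. (Extend it to a Lipschitz convex function, take the maximum with $|x|^{2}/2-B$ for a large constant $B$, and repeat the difference from $|x|^{2}/2$ periodically.)

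Let $\phi\in{\cal P}$, let $f$ be smooth and periodic, and let $k,k^{*}\geq0$ be periodic Lipschitz functions, neither identically zero. Write $O,O^{*}$ for the interiors of their zero sets, and put
$$ {\cal S}=\{v\in{\cal P}:\ v\leq\phi\ {\rm where}\ k>0,\ \ v^{*}\leq\phi^{*}\ {\rm where}\ k^{*}>0\}. $$
In the next statement and its proof, integrals are taken over the torus.

\begin{obs}
There is a function $u\in{\cal S}$ with the following properties.

(i) $u$ is admissible on $O$ and $u^{*}$ is admissible on $O^{*}$.

(ii) If $u$ is $C^{1}$ and strictly convex near a point $x_{0}\in O$, and $Du(x_{0})\in O^{*}$, then near $x_{0}$ it is a smooth solution of (\ref{eqn}) with positive definite Hessian.

If $\psi(t)=-t^{\alpha}$ with $0<\alpha<1/n$, and $\phi$ maximises
$$ {\cal A}(v)=\int\left((\det D^{2}v)^{\alpha}-f(v-\phi)\right) $$
over ${\cal S}$, then we can take $u=\phi$.
\end{obs}

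Put $\epsilon=1$ in the situation of the last sentence, and $\epsilon=0$ otherwise. For an integer $m\geq 1$ let $\sigma(s)=(s+\sqrt{s^{2}+m^{-4}})/2$. This is positive and strictly increasing, with $s_{+}\leq\sigma(s)\leq s_{+}+m^{-2}$. We first solve, for $v\in{\cal P}$, the equation
\begin{equation} Jv^{ij}w_{ij}=R,\ \ \ \ \ \ R=f+P-P^{*}J, \label{pen}\end{equation}
where, with $\xi=Dv$,
$$ P=(mk(x)+\epsilon)\,\sigma(v(x)-\phi(x)),\ \ \ \ P^{*}=(mk^{*}(\xi)+\epsilon)\,\sigma(v^{*}(\xi)-\phi^{*}(\xi)). $$
We have $\int R=\int f+\int P\,dx-\int P^{*}d\xi$. As a function of a constant added to $v$, this increases strictly from $-\infty$ to $\infty$. If it vanishes then $|v-\phi|\leq C$, independently of $m$. Indeed, the oscillation of $v-\phi$ is bounded, and if $v-\phi\geq B>0$ everywhere then $\int P\geq mB\int k$ while $\int P^{*}\leq C/m$. The opposite case is symmetrical.

We use the Leray-Schauder theorem in the space $C^{1/2}$ of periodic H\"older functions. Given $G$ in this space, choose the constant $\lambda$ so that $J=e^{G-\lambda}$ has mean value $1$. There is a solution $v\in{\cal P}\cap C^{2,1/2}$ of $\det D^{2}v=J$, unique up to a constant \cite{kn:CE}, \cite{kn:C2}, and we fix the constant so that $\int R=0$. The cofactor matrix is divergence-free, so for $t\in[0,1]$ the linear equation $Jv^{ij}\hat{w}_{ij}=tR$ has a unique periodic solution with $\min\hat{w}=w((\max J)^{t})$. Define $T_{t}(G)$ by $w(e^{T_{t}(G)})=\hat{w}$. This is a compact continuous family of maps, and $T_{0}=0$.

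At a fixed point $v$ is $C^{4}$ and $\lambda=(t-1)\log\max J\leq0$. In particular a fixed point of $T_{1}$ solves (\ref{pen}). For general $t$ the equation (\ref{Feq}) holds with $\theta$ evaluated at $e^{\lambda}J$ and, since $s\psi''(s)$ is decreasing, with the right hand side multiplied by a function with values in $[0,1]$. For fixed $m$ the functions $P,P^{*}$ are bounded. So, as in Observation 1, both $v$ and $v^{*}$ satisfy (\ref{S}) everywhere. Applying Observation 2(i) to each, with $\omega$ a large ball and $\ell$ a constant, we bound $J$ above and below. Hence $\lambda$ is bounded too. Any limit of such functions $v$ has compact faces, so it is strictly convex by (A). Then (B) bounds the fixed points in $C^{1}$, and we obtain a solution $v_{m}$ of (\ref{pen}).

Pass to a subsequence such that $v_{m}$ converges uniformly to some $u\in{\cal P}$. Then $v_{m}^{*}$ converges uniformly to $u^{*}$. For $v=v_{m}$ and $\xi=Dv(x)$ we have $v(x)+v^{*}(\xi)=x\cdot\xi\leq\phi(x)+\phi^{*}(\xi)$. So, multiplying (\ref{pen}) by $v-\phi$ and integrating by parts,
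\begin{eqnarray}
\lefteqn{\int wJv^{ij}(v-\phi)_{ij}-\int f(v-\phi)}\nonumber\\
&\geq&\int(v-\phi)P\,dx+\int(v^{*}-\phi^{*})P^{*}d\xi\nonumber\\
&\geq&\int(mk+\epsilon)(v-\phi)_{+}^{2}\,dx+\int(mk^{*}+\epsilon)(v^{*}-\phi^{*})_{+}^{2}\,d\xi-\frac{C}{m}. \label{energy}
\end{eqnarray}
Here $(\phi_{ij})$ is a positive matrix-valued measure. By (\ref{theta}) we have $wJ\leq J^{2}\psi''(J)/\theta_{0}\leq C(1+J)$. So the left hand side is at most $n\int wJ+C$, which is bounded. Letting $m\rightarrow\infty$ we see that $u\in{\cal S}$.

Suppose that $\epsilon=1$. Then $w=\alpha J^{\alpha-1}$, and the concavity of $\det^{\alpha}$ shows that the left hand side of (\ref{energy}) is at most ${\cal A}(v_{m})-{\cal A}(\phi)$. By (C) the upper limit of this is at most ${\cal A}(u)-{\cal A}(\phi)\leq0$. Hence $u\leq\phi$ and $u^{*}\leq\phi^{*}$ everywhere, which means that $u=\phi$.

For either value of $\epsilon$ we now know that $P$ tends uniformly to zero for $x\in O$, and $P^{*}$ does so for $\xi\in O^{*}$. Thus (i) follows from Observation 1. In the situation of (ii), the points $x_{0}$ and $Du(x_{0})$ are faces of $u$ and $u^{*}$, and $Dv_{m}\rightarrow Du$ uniformly near $x_{0}$. By (D), applied to $u$ and to $u^{*}$, the determinants of the $v_{m}$ lie between two positive constants near $x_{0}$. So $R\rightarrow f$ there, and by (B) we can pass to the limit in (\ref{pen}). Schauder estimates, applied alternately to $w$ and $u$, show that $u$ is smooth.

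\

We can now prove Theorem 2. Let $u$ be locally convex on $\Omega'$ and equal to $\varphi$ outside $\Omega$. In this setting a face with slope $\xi$ means a connected component $E$ of $\{x:\xi\in\partial u(x)\}$, where $\partial u$ is defined locally. Since $\varphi$ is locally strictly convex, a face which meets $\oOm$ is contained in $\oOm$. It is then compact, connected and locally convex, hence convex by the Tietze-Nakajima theorem. So it has a compact convex neighbourhood $W\subset\Omega'$, on which $u$ and $\varphi$ are convex. Put $h=(u|_{W})^{*}$. Slopes close to $\xi$ are attained in $W$ only at points close to $E$. We claim that, in each part of the theorem, there is a function $u$ with the following properties.
\begin{itemize}
\item[(P1)] $u$ is admissible on each convex open set with closure in $\Omega$.
\item[(P2)] If $E\subset\oOm$ is a face with slope $\xi$, and $\xi\notin D\varphi(E\cap\partial\Omega)$, then $h$ is admissible near $\xi$.
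\item[(P3)] If $u$ is $C^{1}$ and locally strictly convex on $\Omega'$, then in $\Omega$ it is a smooth solution of (\ref{eqn}) with positive definite Hessian.
\end{itemize}

For part (b), take $\phi\in{\cal P}$ equal to $\varphi$ near the convex hull of $\oOm$, and extend $f$ periodically. Let $\tOm$ and $\tOm^{*}$ be the unions of the lattice translates of $\Omega$ and $D\varphi(\Omega)$, and let $k,k^{*}$ be the distances to these sets. The relation $\partial\phi$ matches the complement of $\tOm$ with that of $\tOm^{*}$. If $v\in{\cal S}$, $x\notin\tOm$ and $\xi\in\partial\phi(x)$ then
$$ x\cdot\xi\leq v(x)+v^{*}(\xi)\leq\phi(x)+\phi^{*}(\xi)=x\cdot\xi, $$
so $v(x)=\phi(x)$ and $\xi\in\partial v(x)$. Take $u$ from Observation 5. The displayed formula shows that $u=\varphi$ just outside $\Omega$, and that any face with slope $\xi\notin\tOm^{*}$ contains a point $x\notin\tOm$ with $\xi\in\partial\phi(x)$. So the slopes occurring in (P2) and (P3) lie in $\tOm^{*}=O^{*}$, and all three properties follow.

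For part (a), the competitors are convex on line segments and equal to $\varphi$ outside $\Omega$, so they are uniformly Lipschitz near $\oOm$. By (C) there is a maximiser. Let $u$ be {\it any} maximiser. We apply Observation 5 three times, each time with a function $\phi\in{\cal P}$ which agrees with $u$ near the relevant convex set. We describe $k$ and $k^{*}$ on a single period.
\begin{itemize}
\item For (P1), let $k$ be the distance to the given convex set and $k^{*}=1$. Members of ${\cal S}$ satisfy $v\geq\phi$, with equality outside that set.
\item For (P2), take $\phi=u$ near $W$, let $k=1$ and let $k^{*}$ be the distance to a small ball about $\xi$. Members of ${\cal S}$ satisfy $v\leq\phi$, with equality at each point where $\phi$ has a slope outside the ball. By the hypothesis on $\xi$, if the ball is small then $v=u$ near $\partial W$ and on $W\setminus\Omega$.
\item For (P3), let $k$ and $k^{*}$ be the distances to a small ball $B\subset\Omega$ and to the open set $Du(B)$. As in part (b), members of ${\cal S}$ equal $\phi$ outside $B$.
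\end{itemize}
In each case a member of ${\cal S}$ defines a competitor for $u$. So $\phi$ maximises ${\cal A}$ over ${\cal S}$, and Observation 5 gives the stated property.

Now let $y\in\partial\Omega$, and consider the face through $y$ with slope $D\varphi(y)$. Its other points lie in $\Omega$, since $\varphi$ is strictly convex on $W$. By (P1) and Observation 4, applied to the epigraph of $u|_{W}$, it has no extreme point other than $y$. So this face is $\{y\}$.

Next suppose that $\partial u(y)$ has an extreme point $\xi\neq D\varphi(y)$, and let $E$ be the face through $y$ with slope $\xi$. If $\xi=D\varphi(y')$ with $y'\in E\cap\partial\Omega$ then $E=\{y'\}$, by what we have just proved, so $y'=y$, which is impossible. Hence $h$ is admissible near $\xi$, by (P2). Now $h$ agrees with the smooth function $(\varphi|_{W})^{*}$ on one side of the hypersurface $D\varphi(\partial\Omega)$, near $D\varphi(y)$. The face of $h$ cut out by the tangent plane at $D\varphi(y)$ is $\partial u(y)$. This contradicts Observation 4, applied to the epigraph of $h$. Thus $\partial u(y)=\{D\varphi(y)\}$.

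By these two statements, a face which meets $\Omega$ is a compact subset of $\Omega$. So (P1) and (D) show that $\det D^{2}u$ is locally bounded above in $\Omega$. Let $x_{0}\in\Omega$ and let $\xi$ be an extreme point of $\partial u(x_{0})$. The bound just obtained gives a positive lower bound for $\det D^{2}h$ near $\xi$, while (P2) and (D) give an upper bound. By (A), $\partial u(x_{0})=\{\xi\}$. So $u$ is differentiable everywhere, hence $C^{1}$ on $\Omega'$. The upper bound for $\det D^{2}h$ now gives a positive lower bound for $\det D^{2}u$ near $x_{0}$. By (A) again, every face is a point. Then (P3) shows that $u$ is a classical solution.

Finally, in part (a) any two maximisers are classical solutions, and $\det^{\alpha}$ is strictly concave on positive definite matrices. So they have the same Hessian, and they are equal. This proves Theorem 2.

\

We turn to Theorem 1. Every competitor contains the convex hull of $\Sigma$ and is supported by the tangent planes of $\Sigma$. The normals of $\Sigma$ lie in no closed hemisphere, so the competitors form a compact family, and a maximiser exists by (C). Let $K$ be any maximiser. We take $\alpha=1/(n+2)$ and $f=0$.

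Given $p\in\partial K$, choose affine co-ordinates in which the upward vertical at $p$ points into the interior of $K$. Then near $p$ the body is the epigraph of a convex function $u$. Put
$$ h(\xi)=\sup\{x\cdot\xi-x_{n+1}:\ (x,x_{n+1})\in K\}. $$
The slopes of the supporting planes at $p$ form a compact face of $h$. Let $\Sigma^{*}\subset\bR^{n}$ be the set of slopes of those tangent planes of $\Sigma$ which lie below $K$. This is a closed set with smooth boundary. On it $h$ agrees with the corresponding function for $K_{0}$, which is smooth with positive definite Hessian.

If $p\in M$, changing $u$ on a small ball, while keeping it convex, produces another competitor. Just as for (P1) and (P3), it follows that $u$ is admissible near $p$, and that it is a smooth solution with positive definite Hessian if it is $C^{1}$ and strictly convex. Next let $O^{*}$ be a bounded convex open set whose closure misses $\Sigma^{*}$. If we increase $h$ on $O^{*}$, keeping it convex, we obtain a larger convex body which is still supported by the tangent planes of $\Sigma$, and so is a competitor. By (C) the change in affine area is the change in $\int(\det D^{2}h)^{1-\alpha}$, up to a constant factor. Take $\phi^{*}\in{\cal P}$ equal to $h$ near the closure of $O^{*}$, let $k=1$ and let $k^{*}$ be the distance to $O^{*}$. By (C) again $\phi$ maximises ${\cal A}$ over ${\cal S}$, so $h$ is admissible on $O^{*}$.

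Let $y\in\Gamma$. The tangent plane $T_{y}\Sigma$ meets $\Sigma$ only at $y$, so Observation 4 shows that it meets $K$ only at $y$. Now use co-ordinates adapted to $y$. The face of $h$ formed by the supporting planes at $y$ meets $\Sigma^{*}$ only at the slope of $T_{y}\Sigma$. So Observation 4, applied to the epigraph of $h$, shows that $T_{y}\Sigma$ is the only supporting plane at $y$. Both conclusions are obvious at the other points of $\Sigma$.

It follows that, for $p\in M$, the face of $h$ formed by the supporting planes at $p$ misses $\Sigma^{*}$. By (D), $\det D^{2}h$ is bounded above near this face, so $\det D^{2}u$ has a positive lower bound near $p$. Suppose that some supporting plane meets $K$ in more than one point. The intersection lies in $M$, and at an extreme point of it (D) also gives an upper bound for $\det D^{2}u$. This contradicts (A), so $K$ is strictly convex. Then both bounds hold near every point of $M$, and $M$ is $C^{1}$ by (A). As we noted above, it follows that $M$ is smooth, positively curved and affine maximal. Since $K$ has just one supporting plane at each boundary point, $\partial K$ is $C^{1}$. This proves Theorem 1.

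\section{Examples and discussion}

\begin{enumerate}
\item For minimal hypersurfaces, the failure of the Bernstein theorem goes together with the appearance of singular solutions of the Plateau problem. The affine theory is different. The affine Bernstein theorem was proved for $n=2$ in \cite{kn:TW1}, and recent preprints give a proof for $3\leq n\leq9$ \cite{kn:O1} and a smooth counterexample for $n=10$ \cite{kn:O2}. None of these results is used above, and Theorems 1 and 2 have no critical dimension. The singular solution
$$ u=\left(|x'|^{9}+x_{10}^{2}\right)^{1/2} $$
of \cite{kn:TW1} illustrates why. Its graph contains two rays which end at the origin, but it separates from their supporting planes to order nine. Observations 3 and 4 say that uniformly convex boundary data would force order two, and that a segment of order two cannot end.

\item Some non-degeneracy of the data is needed when $n\geq3$. Let $\varphi$ be Pogorelov's solution of $\det D^{2}\varphi=1$, which is singular along a line \cite{kn:P}, and let $\Omega$ be a small ball centred on the line. Any convex $v$ which equals $\varphi$ outside $\Omega$ has $\int_{\Omega}\det D^{2}v\leq|\Omega|$. By H\"older's inequality, $\varphi$ itself maximises the affine area for its own boundary data.

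\item As explained in \cite{kn:D}, the Legendre transform replaces $\psi(t)$ by $t\psi(1/t)$. This replaces $\theta(t)$ by $1-\theta(1/t)$, so the condition (\ref{theta}) is self-dual. The upper bound on $\theta$ prevents the solution from being flat along a segment in a boundary tangent plane, and the lower bound prevents a corner at the boundary. The limiting cases $\psi=-\log t$ and $\psi=t\log t$, which describe toric K\"ahler metrics of zero scalar curvature, have $\theta=0$ and $\theta=1$ and are not covered. For the first of these, Zhou \cite{kn:Z} proved the interior regularity of maximisers in dimension two.

\item Observation 2(i) is the determinant estimate of Trudinger and Wang \cite{kn:TW1}, who also applied it to the Legendre transform. Test functions with a power of $u^{*}$ plus a constant in the denominator occur in work on Abreu's equation, for example \cite{kn:CHLS}. What is new in Observation 2(ii) is that the denominator may be arbitrarily small, so that the estimate gives a rate of vanishing for the determinant. The approximation of maximisers by solutions of penalised equations comes from \cite{kn:TW2}, and periodic solutions of Abreu's equation were studied in \cite{kn:FS}. We have divided the penalty between $u$ and $u^{*}$ so that each part has a favourable sign in one of the two estimates.

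\item We have proved that the solution is $C^{1}$ up to the boundary, and nothing about its higher derivatives there. We have not proved uniqueness in Theorem 1 or in Theorem 2(b). The existence theory of \cite{kn:TW2} also allows Lipschitz domains, and immersed locally convex data which are neither graphs nor part of the boundary of a convex body. We have not treated those cases.
\end{enumerate}

\end{document}
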